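\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pa}{\partial}
\renewcommand{\H}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ham}{\mathbf H}
\newcommand{\m}{\mathfrak m}
\newcommand{\hf}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Surface tension and integrability of six vertex limit shapes]{Surface Tension and Action-Angle Variables for Limit Shapes of the Inhomogeneous Six Vertex Model}
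\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove, for every $\Delta$ and without any hypothesis on Bethe roots, that the Hamiltonians describing limit shapes of the inhomogeneous six vertex model on a cylinder Poisson commute throughout the disordered phase. We also construct action-angle variables for them near every generic point of the phase space. The main step is a proof of the Bethe ansatz formula for the surface tension at all disordered slopes.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Limit shapes of the six vertex model are described by a variational problem whose Lagrangian is the surface tension $\sigma$. On a cylinder the Euler--Lagrange equation is a Hamiltonian system, and Reshetikhin and Sridhar \cite{RS} found a Poisson commuting family containing its Hamiltonian. Keating, Reshetikhin and Sridhar \cite{KRS} extended this to spectral parameters which vary from column to column. Their theorem is conditional: it relies on two conjectures about complex Bethe roots and on smoothness of the free energy. It is worked out for $\Delta<-1$ and small inhomogeneities. They conjectured that the flow is integrable and asked for action-angle variables. The preprint \cite{Ri} asserts integrability in the setting of \cite{KRS}; we do not use it.

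The obstacle to an unconditional theorem is the free energy in a horizontal field. A formula for it was derived non-rigorously by Sutherland, Yang and Yang \cite{SYY}; see also \cite{BS,NK}. In zero field and for $\Delta<1$ the roots are real, and the formula is proved in \cite{YY,Ko,DKKMT}. The closest result in a nonzero field is that of Bufetov and Obukhov \cite{BO}. They prove condensation of the complex roots for square ice in a range of densities and fields, and obtain supporting planes of $\sigma$. Bufetov \cite{Bu} has announced domain wall limit shapes for $\Delta<-1$ and $-1<\Delta\le\frac12$ by the same strategy. Strict convexity of $\sigma$ for $c\ge\max(a,b)$ is due to Lammers and Tassy \cite{LT}.

In this paper we remove the hypotheses of \cite{KRS} and construct the variables asked for there. Theorem \ref{thm:sigma} computes $\sigma$ for every $\Delta\in\R$ at every disordered slope. For $\Delta<1$ these are all interior slopes except the center, and for $\Delta\ge1$ they are all interior slopes outside the coexistence lens. The theorem shows that $\sigma$ is real analytic there, with positive definite Hessian of determinant $\pi^2/Z^4$, where $Z$ is the dressed charge. For square ice, this identification is left as Conjecture 4.6 in \cite{BO}. Theorem \ref{thm:comm} gives Poisson commutativity for all $\Delta$ and for inhomogeneities of any size compatible with positive weights. Theorem \ref{thm:aa} gives the action-angle variables, and Theorem \ref{thm:hod} linearizes the Euler--Lagrange equation when both rows and columns are inhomogeneous.

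We never follow the Bethe roots far into the complex plane. We start from a lattice whose roots are real and insert a small density of columns with a different spectral parameter, which moves the roots only slightly. We then read the same partition function from column to column. The column transfer matrices commute, so the free energy is exactly linear in the density of inserted columns, and its coefficient is a free energy in a field which need not be small. This use of the Yang--Baxter equation is in the spirit of Baxter's $Z$-invariance \cite{Ba2}. Together with the symmetries of the model it reaches every disordered slope.

Section \ref{sec:model} fixes the weights and recalls the Bethe ansatz. Section \ref{sec:thermo} relates $\sigma$ to the transfer matrices in both directions. The integral equations are studied in section \ref{sec:int}, and $\sigma$ is computed in section \ref{sec:free}. Section \ref{sec:shape} contains the results on limit shapes. Section \ref{sec:concl} lists what remains open.

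\section{The six vertex model and its transfer matrices}\label{sec:model}

\subsection{The weights}
A configuration is an integer valued function $h$ on the faces of the square lattice, defined up to a constant, which increases by $0$ or $1$ at each step right or up. An edge is occupied if $h$ jumps across it. A vertex has weight $a$ if its four edges are in the same state, weight $b$ if the horizontal edges are in one state and the vertical edges in the other, and weight $c=1$ otherwise. Put $\Delta=(a^2+b^2-1)/2ab$ and $\omega=\sqrt{|1-\Delta^2|}$.

Let $a(u),b(u)$ be the solutions of $f''=(\Delta^2-1)f$ with
\[
a(0)=1,\quad a'(0)=\Delta,\qquad b(0)=0,\quad b'(0)=1 .
\]
They are entire in $(u,\Delta)$. Let $\ell\in(0,\infty]$ be the first positive zero of $a$. This is Baxter's parametrization in a uniform scale:
\[
\begin{array}{c|c|c|c}
\Delta& a(u)&b(u)&\ell\\ \hline
-\cosh\eta&\sinh(\eta-\omega u)/\omega&\sinh(\omega u)/\omega&\eta/\omega\\
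-\cos\gamma&\sin(\gamma-\omega u)/\omega&\sin(\omega u)/\omega&\gamma/\omega\\
\cosh\eta&\sinh(\eta+\omega u)/\omega&\sinh(\omega u)/\omega&\infty
\end{array}
\]
Here $\eta>0$ and $0<\gamma<\pi$. For $\Delta=\pm1$ we have $a=1\pm u$ and $b=u$. The range $0<u<\ell$ gives all positive weights except those with $b\ge a+c$. These reduce to the case $a\ge b+c$ by the substitution $h(x,y)\mapsto h(x,-y)+y$, which exchanges $a$ and $b$.

For $\Delta<1$ we have $a(u)=b(\ell-u)$. For $\Delta\ge1$ we have $a(u)=b(u+\ell')$, where $b(\ell')=1$. With $S(\mu)=-ib(i\mu)$ and real $u,\mu$,
\begin{equation}\label{eq:ab}
ab'-a'b=1,\quad |a(u+i\mu)|^2=a(u)^2+S(\mu)^2,\quad |b(u+i\mu)|^2=b(u)^2+S(\mu)^2 .
\end{equation}

\subsection{Transfer matrices}
Consider rows with spectral parameter $u$, and let the $k$-th column have weights $(a_k(u),b_k(u))$. An \emph{ordinary} column with parameter $v$ has weights $(a(u-v),b(u-v))$. A \emph{crossed} column with parameter $v$ has weights $(b(v-u),a(v-u))$. For $\Delta<1$ the latter is the ordinary column with parameter $v-\ell$.

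The field $H$ gives a factor $e^{H/2}$ to each occupied horizontal edge and $e^{-H/2}$ to each empty one. The field $V$ does the same for vertical edges. The row transfer matrix of period $N$ in the field $H$ preserves the number $n$ of occupied edges. For positive weights each of its blocks is irreducible with positive diagonal. So the largest eigenvalue $\Lambda_{N,n}$ of the block is simple and depends analytically on the parameters. The same holds for column transfer matrices.

\begin{lem}\label{lem:comm}
The column transfer matrices of ordinary and crossed columns with the same $\Delta$, $V$ and height commute.
\end{lem}
\begin{proof}
For ordinary columns this is Baxter's theorem \cite{Ba}. This covers $|\Delta|<1$, and the matrix elements are entire in $\Delta,u,v$.
\end{proof}

\subsection{The Bethe ansatz}
The Bethe equations for $\lambda_1,\dots,\lambda_n$ are
\begin{equation}\label{eq:BE}
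e^{-NH}\prod_{k=1}^N\frac{a_k(\lambda_j)}{b_k(\lambda_j)}=(-1)^{n-1}\prod_{l=1}^n\frac{a(\lambda_j-\lambda_l)}{a(\lambda_l-\lambda_j)} .
\end{equation}
Put
\begin{equation}\label{eq:Lambda}
\Lambda_+=e^{-\frac{NH}2}\prod_k a_k(u)\prod_j\frac{a(\lambda_j-u)}{b(\lambda_j-u)},\qquad
\Lambda_-=e^{\frac{NH}2}\prod_k b_k(u)\prod_j\frac{a(u-\lambda_j)}{b(u-\lambda_j)} .
\end{equation}
We need two standard facts \cite{KBI}, and only near $\Delta=0$.
\begin{enumerate}
\item[(B1)] Let all columns be ordinary, and let the $\lambda_j$ solve \eqref{eq:BE}, with no factor vanishing and with $b(\lambda_j-\lambda_l)\neq0$ for $j\ne l$. Then the Bethe vector, which is continuous in all parameters, is zero or an eigenvector with eigenvalue $\Lambda_++\Lambda_-$.
\item[(B2)] If also $\Delta=H=0$ and all columns have parameter $v$, its component with occupied edges $x_1<\dots<x_n$ is a nonzero constant times $\det(\zeta_j^{x_l})$. Here $\zeta_j$ is $a(\lambda_j-v)/b(\lambda_j-v)$ or its inverse, according to the orientation of the row.
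\end{enumerate}

\section{The thermodynamic limit}\label{sec:thermo}

Let the column weights be positive and periodic in $k$, and let $N$ be a multiple of the period. Denote by $W^{n,m}_{N,M}$ the zero field partition function of the $N\times M$ torus with $n$ occupied vertical edges in each row and $m$ occupied horizontal edges in each column. Its \emph{slope} is $(\frac nN-\frac12,\frac mM-\frac12)\in\square=[-\hf,\hf]^2$. The next statement is of a standard kind \cite{CKP,Sh}. We include a proof because we need it for all weights and all aspect ratios.

\begin{prop}\label{prop:sigma}
There is a continuous convex function $\sigma$ on $\square$ such that $\frac1{NM}\log W^{n,m}_{N,M}\to-\sigma(s,t)$ whenever $N,M\to\infty$ and the slope tends to $(s,t)$.
\end{prop}
\begin{proof}
Define $-\sigma(s,t)$ as the largest limit point over all such sequences. If $(s,t)\in\pa\square$, all but $o(NM)$ edges of one direction are in the same state. There are then $e^{o(NM)}$ configurations, and up to a factor $e^{o(NM)}$ the largest weight is that of the best configuration of straight lines. Its logarithm per site converges.

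Let $(s,t)$ be interior and $\varepsilon>0$. Choose a torus with sides larger than $1/\varepsilon$, slope within $\varepsilon$ of $(s,t)$, and logarithmic weight per site at least $-\sigma-\varepsilon$. Some choice of the edge states along two generating cycles carries a fraction $2^{-N-M}$ of its weight. Configurations with these states can be placed side by side independently. So for large $L_0$ divisible by $NM$ we get a family of height functions on an $L_0\times L_0$ block with common boundary values. They are within $O(\varepsilon L_0)$ of a linear function of slope $(s,t)$, and their total weight is at least $\exp(-L_0^2(\sigma+O(\varepsilon)))$.

Now take a much larger torus whose slope is within $\varepsilon$ of $(s,t)$, and let $\phi$ be the linear height profile with that slope. Pack the torus with such blocks, aligned with the weights and separated by corridors of width $C_0\varepsilon L_0$. Shift the heights in each block by an integer so that they are within $O(\varepsilon L_0)$ of $\phi$. Put $d(P,P')=(x-x')_++(y-y')_+$. As the slope is interior, $\phi(P)-\phi(P')\le d(P,P')-c_0|P-P'|$ with $c_0>0$. Hence for large $C_0$ the inequality $h(P)-h(P')\le d(P,P')$ holds on the union of the blocks, lifted to the plane. Then $\min_{P'}(h(P')+d(P,P'))$ extends $h$ to a configuration on the torus. The corridors cost $O(\varepsilon)$ per site, so the lower limit is at least $-\sigma-O(\varepsilon)$.

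Thus the limit exists along every sequence, and this implies continuity. Finally, repeat the packing with a continuous profile $\phi$ whose slope alternates between two rational interior values on parallel strips of equal width. This gives midpoint convexity.
\end{proof}

Define the semigrand canonical free energies of rows and of columns,
\[
\H(s,H)=\max_t\,(Ht-\sigma(s,t)),\qquad \G(t,V)=\max_s\,(Vs-\sigma(s,t)).
\]
Letting $M\to\infty$ first in Proposition \ref{prop:sigma}, we get
\begin{equation}\label{eq:Hlim}
\tfrac1N\log\Lambda_{N,n}\to\H(s,H)\qquad\text{as }N\to\infty,\ \tfrac nN-\hf\to s .
\end{equation}
Letting $N\to\infty$ first, we get the same description of $\G$ by the product of the column transfer matrices over one period, normalized per site. We write $\sigma_w,\H_w,\G_w$ for the homogeneous model with weights $a(w),b(w)$. Transposition and arrow reversal give
\begin{equation}\label{eq:sym}
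\sigma_w(s,t)=\sigma_w(t,s)=\sigma_w(-s,-t),\qquad \G_w=\H_w .
\end{equation}

\begin{lem}\label{lem:leg}
Suppose $\H$ is differentiable at $(s,H)$, and put $t=\pa_H\H$, $V=-\pa_s\H$. Then $(V,H)$ belongs to the subdifferential $\pa\sigma(s,t)$, and $\G(t,V)=\H(s,H)-Ht+Vs$.
\end{lem}
\begin{proof}
The maximum defining $\H(s,H)$ is attained at $t$. Since $\H$ is concave in $s$, we have $Ht'-\sigma(s',t')\le\H(s',H)\le Ht-\sigma(s,t)-V(s'-s)$ for all $(s',t')$. Both claims follow.
\end{proof}

\section{Analysis of the integral equations}\label{sec:int}

\subsection{Kernels and sources}
If $|\Delta|\le1$, put $\alpha_*=\infty$ and $X=\R$. Otherwise put $\alpha_*=\pi/2\omega$ and $X=\R/2\alpha_*\ZZ$. For $0<\delta<\ell$ define
\[
K(\mu)=\frac{-\Delta}{\pi(1+S(\mu)^2)},\qquad \Theta(\mu)=2\pi\int_0^\mu K,\qquad p_\delta(\mu)=i\log\frac{a(\delta+i\mu)}{b(\delta+i\mu)},
\]
and $\check p_\delta(\mu)=-p_\delta(-\mu)$. The logarithm is real at $\mu=0$ and holomorphic near $(-\alpha_*,\alpha_*)$. Differentiation shows that $e^{-i\Theta(\mu)}=a(i\mu)/a(-i\mu)$.

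We use the Poisson kernels on $X$ and their Fourier transforms,
\[
\Pi_\delta(\mu)=\frac1\pi\Re\frac{b'}{b}(\delta+i\mu)=\frac{b(\delta)b'(\delta)}{\pi(b(\delta)^2+S(\mu)^2)},\qquad
\widehat\Pi_\delta(k)=\frac{\sinh(\m-\delta)k}{\sinh \m k}.
\]
Here $\m=\pi/2\omega$ if $|\Delta|<1$. Otherwise $\m=\infty$, and the last expression means $e^{-\delta|k|}$. For real $\mu$,
\begin{equation}\label{eq:poisson}
\begin{aligned}
K&=\Pi_\ell,&\quad \tfrac1{\pi}\Re p_\delta'&=\Pi_\delta+\Pi_{\ell-\delta}&&(\Delta<1),\\
K&=-\Pi_{\ell'},&\quad \tfrac1{\pi}\Re p_\delta'&=\Pi_\delta-\Pi_{\delta+\ell'}&&(\Delta\ge1).
\end{aligned}
\end{equation}
The kernel $K$ has constant sign, and $\int_X|K|\le1$.

A \emph{Fermi point} is a pair $z=(\alpha,\beta)$ with $0<\alpha<\alpha_*$ and $\beta\in\R$. Let $C$ be the segment from $A=-\alpha-i\beta$ to $B=\alpha-i\beta$. Then
\begin{equation}\label{eq:norm}
\sup_{\mu\in C}\int_C|K(\mu-\nu)|\,d\nu<1 .
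\end{equation}
So $1+K$ is invertible on continuous functions on $C$, and its inverse is analytic in the parameters.

A \emph{source} is a function $p$, holomorphic near $C$, with $p(-\bar\mu)=-\overline{p(\mu)}$. It defines $\rho,q,\tau$ and $H$ by
\begin{equation}\label{eq:rho}
(1+K)\rho=\frac{p'}{2\pi},\qquad q=\int_C\rho,\qquad \tau(\mu)=p(\mu)-iH-\int_C\Theta(\mu-\nu)\rho(\nu)\,d\nu,
\end{equation}
and the condition $\tau(A)+\tau(B)=0$. The numbers $q,H$ are real and linear in $p$. The functions $\rho,\tau$ are holomorphic near $C$, with $\tau'=2\pi\rho$ and $\tau(B)=\pi q$. Translating $C$ to the real axis replaces $p_\delta$ by $p_{\delta+\beta}$ and $\check p_\delta$ by $\check p_{\delta-\beta}$. For $\beta=0$ the source $\check p_\delta$ has the same $q$ as $p_\delta$ and the opposite $H$.

\subsection{Positivity}
Put $s_*(\delta)=0$ for $\Delta\le1$ and $s_*(\delta)=-\hf\tanh\omega\delta$ for $\Delta>1$. The next proof compares $\rho$ with the solution on all of $X$. This device goes back to Yang and Yang and is used in \cite{DKKMT,BO}.

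\begin{lem}\label{lem:pos}
Let $\beta=0$ and $p=p_\delta$. Then $\Re\rho>0$ on $C$, and $q-\hf\to s_*(\delta)$ as $\alpha\to\alpha_*$. If $\Delta=1$, then $|\pa_\delta q|\le1/\delta$.
\end{lem}
\begin{proof}
The function $f=\Re\rho$ solves the equation with right side $\Re p'_\delta/2\pi$, and $q=\int_Cf$. By \eqref{eq:poisson}, a solution of the same equation on $X$ is
\[
\varrho=\hf\Pi_\delta\quad(\Delta\ge1),\qquad
\varrho(\mu)=\frac1{2\ell}\Re\frac1{\sin(\pi(\delta+i\mu)/\ell)}\quad(\Delta<1),
\]
the latter being periodized when $\Delta<-1$. Indeed, in the second case $\widehat\varrho=\cosh((\ell/2-\delta)k)/(2\cosh(\ell k/2))$. The function $\varrho$ is positive and even, with integral $\hf$. For $\Delta>0$ it is strictly decreasing on $[0,\alpha_*)$.

Let $\Delta\le0$, so that $\ell\le\m$. Define $R$ by
\[
\widehat R=\frac{\widehat K}{1+\widehat K}=\frac{\sinh(\m-\ell)k}{\sinh(\m-\ell/2)k}\cdot\frac1{2\cosh(\ell k/2)} .
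\]
Both factors are transforms of nonnegative functions, so $R\ge0$ and $\int R\le\hf$. Extend $f$ to $X$ by its equation. Then $f=\varrho+R*(1_{X\setminus C}f)$. Iterating gives $f\ge\varrho$ and $\int_{X\setminus C}f\le2\int_{X\setminus C}\varrho$. The last integral tends to $0$ as $\alpha\to\alpha_*$, and so $q\to\hf$.

Let $\Delta>0$, so that $-K>0$. For $\mu\in C$ the Neumann series gives
\begin{equation}\label{eq:exit}
f(\mu)=\varrho(\mu)-\int_{X\setminus C}\varrho\,d\chi_\mu .
\end{equation}
Here $\chi_\mu$ is the exit distribution from $C$ of the random walk with kernel $-K$ started at $\mu$. It is absolutely continuous and independent of $\delta$. Its mass is at most $1$, and equals $1$ if $\Delta\ge1$. Hence $f(\mu)>\varrho(\mu)-\varrho(\alpha)\ge0$. If $\Delta\le1$, then $0\le\int_C(\varrho-f)\le2\alpha\varrho(\alpha)\to0$. If $\Delta>1$, then $q\to\hf-2\alpha_*\varrho(\alpha_*)=\hf-\hf\tanh\omega\delta$. For $\Delta=1$, differentiate \eqref{eq:exit} and use $|\pa_\delta\varrho|\le1/(2\pi(\delta^2+\mu^2))$.
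\end{proof}

\subsection{Variation of the Fermi point}
Let $Z(\mu)=((1+K)^{-1}1)(\mu)$. Its value at $B$ depends only on $\alpha$. We denote this value by $Z$ and put
\[
\kappa(\alpha)=\pi/Z^2 .
\]
The following identities are versions of those in \cite{NK,KS,KRS}.

\begin{lem}\label{lem:var}
We have $Z>0$. Let $p,\tilde p$ be fixed sources, and let $d$ be the differential in $z$. Then
\begin{gather}
2\pi\rho(B)\,dB=\frac\pi Z\,dq+iZ\,dH,\label{eq:CR}\\
d\Big(-i\int_C\tilde p\,\rho\Big)=\tilde q\,dH+\tilde H\,dq .\label{eq:dE}
\end{gather}
\end{lem}
\begin{proof}
Write $d\tau(\mu)$ for the differential at fixed $\mu$. The endpoint conditions give
\begin{equation}\label{eq:ends}
d\tau(B)+2\pi\rho(B)\,dB=\pi\,dq,\qquad d\tau(A)+2\pi\rho(A)\,dA=-\pi\,dq .
\end{equation}
Differentiate the formula for $\tau$, integrate by parts, and use \eqref{eq:ends}:
\begin{equation}\label{eq:dtau}
(1+K)\,d\tau=-i\,dH-\hf\big(\Theta(\cdot-A)+\Theta(\cdot-B)\big)\,dq .
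\end{equation}
Solving this and evaluating at $B$, we find $2\pi\rho(B)dB=Y\,dq+iZ\,dH$, where $Y$ is real and depends only on $\alpha$. On the other hand, differentiating the equation for $\rho$ gives
\[
\pa_\alpha q=(\rho(A)+\rho(B))\Big(1-\int_CK(B-\nu)Z(\nu)\,d\nu\Big)=2Z\Re\rho(B).
\]
By Lemma \ref{lem:pos} there is a source with $\Re\rho(B)\ne0$, so $YZ=\pi$. This proves \eqref{eq:CR}. It also shows that $Z\neq0$, and $Z\to1$ as $\alpha\to0$.

Next, \eqref{eq:ends} and integration by parts give
\[
d\int_C\tilde p\rho=\hf(\tilde p(A)+\tilde p(B))\,dq-\int_C\tilde\rho\,(1+K)\,d\tau .
\]
Substitute \eqref{eq:dtau}. The coefficient of $dH$ is $i\tilde q$. The coefficient of $dq$ is $i\tilde H$, because $\tilde\tau(A)+\tilde\tau(B)=0$.
\end{proof}

\subsection{The space of Fermi points}
For a function of $(\alpha,\beta)$ put
\[
d^cf=\kappa(\alpha)\,(\pa_\beta f\,d\alpha-\pa_\alpha f\,d\beta).
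\]
We call $f$ \emph{$\kappa$-harmonic} if $d^cf$ is closed, that is, if $\operatorname{div}(\kappa\nabla f)=0$. Such functions are real analytic. We write $f^*$ for a local primitive of $d^cf$.

For $0<\delta<\ell$, let $s(\alpha,\delta)=q-\hf$ and $H(\alpha,\delta)$ be the quantities \eqref{eq:rho} for the source $p_\delta$ and $\beta=0$. The variable $\delta$ now plays the role of $\beta$.

\begin{lem}\label{lem:ext}
The functions $s,H$ extend analytically to $(0,\alpha_*)\times\R$, with $dH=d^cs$ and $ds\neq0$ everywhere. The function $s$ is odd in $\delta$ and $H$ is even. If $\Delta<1$, both change sign under $\delta\mapsto\delta+\ell$. For $0<\delta<\ell$, the function $s(\cdot,\delta)$ increases strictly from $-\hf$ to $s_*(\delta)$.
\end{lem}
\begin{proof}
Since $dB=d\alpha-i\,d\beta$, equation \eqref{eq:CR} gives $dH=d^cs$ for $0<\delta<\ell$. We have $\pa_\alpha s=2Z\Re\rho(B)>0$. Also $|p'_\delta|\le1/(a(\delta)b(\delta))$ by \eqref{eq:ab}, so
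\begin{equation}\label{eq:small}
q=O(\alpha)\ \text{ as }\alpha\to0,\ \text{ uniformly for $\delta$ bounded away from $0$ and $\ell$.}
\end{equation}
With Lemma \ref{lem:pos} this proves the last claim.

By \eqref{eq:poisson}, as $\delta\to0$,
\[
q=\frac1{2\pi}\int_CZ(\mu)\Re p'_\delta(\mu)\,d\mu\to\hf\big((1+K)Z\big)(0)=\hf ,
\]
locally uniformly in $\alpha$. Thus $s$ vanishes on $\delta=0$. Since $\kappa$ does not depend on $\delta$, the odd reflection of $s$ is $\kappa$-harmonic, and its conjugate $H$ is even. For $\Delta<1$ we have $p_{\ell-\delta}=\check p_\delta$, so $(s,H)(\alpha,\ell-\delta)=(s,-H)(\alpha,\delta)$. This gives the antiperiodic extension. It remains to check $ds\ne0$ on the lines of reflection. There $s=0$, and $s<0$ on one side, so Hopf's lemma applies.
\end{proof}

For $\Delta<1$ let $\F=(0,\alpha_*)\times(\R/2\ell\ZZ)$. For $\Delta\ge1$ let $\F$ consist of two copies of $(0,\alpha_*)\times\R$. For $v\in\R$ define functions on $\F$ by
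\[
s_v(z)=s(\alpha,\beta-v),\qquad H_v(z)=H(\alpha,\beta-v),
\]
with both signs reversed on the second copy. Then $dH_v=d^cs_v$, and $(s_v,H_v)$ is a local diffeomorphism because its Jacobian is $-\kappa|\nabla s_v|^2$.

\section{The free energy in the disordered phase}\label{sec:free}

\subsection{A lattice with dilute defects}
Fix $z_0=(\alpha_0,0)$ and real numbers $u,v$ with
\begin{equation}\label{eq:range}
0<u-v<\ell,\qquad -\ell<v<0,\qquad 0<|u|<\ell/2 .
\end{equation}
Put $\delta=\ell/2$ if $\Delta<1$, and choose any $\delta>|u|$ if $\Delta\ge1$. In the \emph{background} lattice, ordinary columns with parameter $-\delta$ alternate with crossed columns with parameter $\delta$. After every $d$ such pairs insert one ordinary column with parameter $v$. The density of these defects is $\epsilon=1/(2d+1)$, and $\epsilon=0$ refers to the background. All weights are positive. Let $\H^\epsilon,\G^\epsilon$ be the free energies, and put
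\[
p^0=\hf(p_\delta+\check p_\delta),\qquad p^\epsilon=(1-\epsilon)p^0+\epsilon\,p_{-v}.
\]
For $z$ near $z_0$, let $s^\epsilon=q-\hf$ and $H^\epsilon$ be the quantities \eqref{eq:rho} for the source $p^\epsilon$. By linearity,
\begin{equation}\label{eq:lin}
(s^\epsilon,H^\epsilon)=(1-\epsilon)(s^0,H^0)+\epsilon\,(s_v,H_v).
\end{equation}
At $z_0$ we have $H^0=0$, and the density $\rho^0$ is the positive function $\Re\rho$ of Lemma \ref{lem:pos}. Put $q_0=\int_C\rho^0$.

\subsection{The largest eigenvalue}

\begin{prop}\label{prop:bethe}
For all sufficiently small $\epsilon$, including $\epsilon=0$, the function $z\mapsto\H^\epsilon(s^\epsilon,H^\epsilon)$ is smooth near $z_0$, and its differential is $s_u\,dH^\epsilon+H_u\,ds^\epsilon$.
\end{prop}
\begin{proof}
With $\lambda_j=i\mu_j$ and $I_j=j-\frac{n+1}2$, equations \eqref{eq:BE} follow from
\begin{equation}\label{eq:logBE}
\mathcal B_j(\mu):=p^\epsilon(\mu_j)-iH-\frac1N\sum_l\Theta(\mu_j-\mu_l)-\frac{2\pi I_j}N=0 .
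\end{equation}

\emph{Step 1: a path of parameters.}
We join $(\Delta,\delta,u,v)$ to a free fermion point. First move $v$ linearly to $-\delta$. Then move $(\Delta,\delta)$ to $(0,\pi/4)$, keeping $v=-\delta$ and keeping $u/\delta$ fixed. If $\Delta<1$, do this with $\delta=\ell/2$. If $\Delta\ge1$, first decrease $\delta$ below $\pi/4$, then decrease $\Delta$ to $0$, and then increase $\delta$ to $\pi/4$. Along the path the weights are positive and $q_0-\hf<s_*(\delta)$. By Lemma \ref{lem:ext} there is a unique $\alpha$, continuous along the path and near it, for which the background has $q=q_0$ at the Fermi point $(\alpha,0)$. Let $\rho^0,\tau^0$ be the corresponding functions, and define the real points $\mu_j^0$ by $\tau^0(\mu^0_j)=2\pi q_0I_j/n$.

\emph{Step 2: existence of the roots.}
Put $e=\epsilon+|H|+|n/N-q_0|+1/N$, and use the supremum norm on $\mathbb C^n$. The following estimates are uniform in $N$ and in a neighborhood of the path. For Lipschitz $f$ we have $\frac1N\sum f(\mu^0_l)=\int_Cf\rho^0+O(e)$. Therefore $\mathcal B(\mu^0)=O(e)$ and
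\[
D\mathcal B(\mu^0)=(1+\mathcal K)\operatorname{diag}\big(2\pi\rho^0(\mu^0_j)\big)+O(e),\qquad
\mathcal K_{jl}=\frac{K(\mu_j^0-\mu_l^0)}{N\rho^0(\mu_l^0)} .
\]
The row sums of $|\mathcal K|$ are $\int_C|K(\mu^0_j-\nu)|d\nu+O(e)$. By \eqref{eq:norm}, $D\mathcal B(\mu^0)^{-1}$ is bounded for small $e$. The second derivative of $\mathcal B$ is bounded on a ball of fixed radius about $\mu^0$.

So there is a small $r>0$ such that, for small $e$, the map $\mu\mapsto\mu-D\mathcal B(\mu^0)^{-1}\mathcal B(\mu)$ is a $\hf$-contraction of the ball of radius $r$ about $\mu^0$ into itself. Hence \eqref{eq:logBE} has a unique solution $\mu$ in this ball, and
\begin{equation}\label{eq:stab}
\|\mu-\mu'\|=O(\|\mathcal B(\mu')\|)\qquad\text{for every $\mu'$ in the ball.}
\end{equation}
By the implicit function theorem, $\mu$ is analytic in $(\Delta,\delta,u,v,H)$. We take $r$ smaller than $|u|$ along the path, so that $\Lambda_\pm$ are analytic too.

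\emph{Step 3: identification of the eigenvalue.}
We continue from $\Delta=0$, as in \cite{YY,DKKMT}. At the end of the path, with $H=0$, the lattice is homogeneous and $\Theta=0$. By (B2), the components of the Bethe vector are proportional to
\[
\det\big(e^{2\pi iI_jx_l/N}\big)=\mathrm{const}\cdot\prod_{l<l'}\sin\frac{\pi(x_{l'}-x_l)}N ,
\]
and the product is positive. So $\Lambda_++\Lambda_-=\Lambda_{N,n}$ at this point. Nearby, all columns are ordinary and the Bethe vector is nonzero. By (B1) and the simplicity of $\Lambda_{N,n}$, the equality holds on an open set of parameters. Both sides are analytic, so it holds along the whole path for all small $e$.

\emph{Step 4: the limit $N\to\infty$.}
Return to the original parameters. Let $(\epsilon,z)$ be close to $(0,z_0)$, let $\rho,q,\tau$ correspond to $p^\epsilon$ and $z$, and take $H=H^\epsilon(z)$ and $n/N\to q$. The function $\tau$ is uniformly close to $\tau^0$ on a complex neighborhood of $[-\alpha_0,\alpha_0]$, and $(\tau^0)'>0$ on that segment. So $\tau^{-1}$ maps $[-\pi q,\pi q]$ onto an arc from $A$ to $B$ close to the segment, and the points $\mu'_j=\tau^{-1}(2\pi qI_j/n)$ lie in the ball of Step 2. By Cauchy's theorem,
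\[
\frac1N\sum_j f(\mu_j')\to\int_Cf\rho
\]
for $f$ holomorphic in the neighborhood. In particular $\mathcal B(\mu')\to0$. By \eqref{eq:stab} the true roots have the same limiting averages.

\emph{Step 5: the dominant term.}
Let $u=-y<0$. For $\epsilon=H=0$ and real roots, \eqref{eq:Lambda} and \eqref{eq:ab} give
\[
\Big|\frac{\Lambda_-}{\Lambda_+}\Big|^{1/N}\le\frac{M_1}{M_2},\qquad M_1=\max\Big(1,\frac{|a(-y)|}{a(y)}\Big),\qquad
M_2=\Big(\frac{a(\delta-y)\,b(\delta+y)}{b(\delta-y)\,a(\delta+y)}\Big)^{1/2}.
\]
Since $a/b$ decreases, $M_2>1$. If $\Delta\ge0$, then $M_1=1$, because $a(\pm y)=b'(y)\pm\Delta b(y)$ and $b'(y)>0$. If $\Delta<0$, strict concavity of $\log b$ gives
\[
M_1=\frac{b(\ell+y)}{b(\ell-y)}<\frac{b(\ell/2+y)}{b(\ell/2-y)}=M_2 .
\]
The strict inequality persists for small $e$, since the roots are within $O(e)$ of $\mu^0$. So $\Lambda_-/\Lambda_+\to0$. For $u>0$ the same estimate holds with $\Lambda_+$ and $\Lambda_-$ exchanged. By \eqref{eq:Hlim}, up to a constant independent of $z$,
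\[
\H^\epsilon(s^\epsilon,H^\epsilon)=
\begin{cases}-\hf H^\epsilon-i\int_Cp_{-u}\,\rho,&u<0,\\[2pt] \phantom{-}\hf H^\epsilon+i\int_C\check p_u\,\rho,&u>0.\end{cases}
\]
Now apply \eqref{eq:dE}. The pair $(\tilde q-\hf,\tilde H)$ equals $(s_u,H_u)$ in the first case. In the second it equals $(s,-H)(\alpha,u-\beta)=(-s_u,-H_u)$. Both cases give the stated differential.
\end{proof}

\subsection{Exchanging rows and columns}

\begin{prop}\label{prop:sub}
For all $z\in\F$ and $0<u-v<\ell$,
\begin{equation}\label{eq:sub}
(-H_u,H_v)\in\pa\sigma_{u-v}(s_v,s_u).
\end{equation}
\end{prop}
\begin{proof}
First let $z$ be near $z_0$ and assume \eqref{eq:range}. By \eqref{eq:CR} and $\rho^0(\alpha_0)>0$, the map $(s^\epsilon,H^\epsilon)$ is a local diffeomorphism for small $\epsilon$. Proposition \ref{prop:bethe} and Lemma \ref{lem:leg} then give
\[
\G^\epsilon(s_u,-H_u)=\H^\epsilon(s^\epsilon,H^\epsilon)-H^\epsilon s_u-H_us^\epsilon ,
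\]
and therefore
\begin{equation}\label{eq:dG}
d\,\G^\epsilon(s_u,-H_u)=-H^\epsilon\,ds_u-s^\epsilon\,dH_u .
\end{equation}
The arguments of $\G^\epsilon$ here do not depend on $\epsilon$.

By Lemma \ref{lem:comm}, the column transfer matrices share their positive eigenvector in each block. The largest eigenvalue of their product is thus the product of their largest eigenvalues. With \eqref{eq:sym} this gives the exact identity
\[
\G^\epsilon=(1-\epsilon)\,\G^0+\epsilon\,\H_{u-v}.
\]
Use \eqref{eq:dG} for one small $\epsilon>0$ and for $\epsilon=0$, together with \eqref{eq:lin}. The result is
\[
d\,\H_{u-v}(s_u,-H_u)=-H_v\,ds_u-s_v\,dH_u .
\]
Since $(s_u,-H_u)$ is a local diffeomorphism, Lemma \ref{lem:leg} gives $(H_v,-H_u)\in\pa\sigma_{u-v}(s_u,s_v)$. By \eqref{eq:sym} this is \eqref{eq:sub}.

On the first sheet of $\F$, statement \eqref{eq:sub} depends only on $\alpha$, $\delta_1=\beta-v$ and $\delta_2=\beta-u$. The graph of $\pa\sigma_{u-v}$ is closed, so we have proved it whenever
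\begin{equation}\label{eq:good}
0\le\delta_1\le\ell,\qquad|\delta_2|\le\ell/2 .
\end{equation}
By \eqref{eq:sym} and Lemma \ref{lem:ext}, it is invariant under $(\delta_1,\delta_2)\mapsto(-\delta_2,-\delta_1)$. For $\Delta<1$ it is also invariant under adding $\ell$ to both variables.

Let $\Delta\ge1$. Since $\delta_1>\delta_2$, one of $(\delta_1,\delta_2)$ and $(-\delta_2,-\delta_1)$ satisfies \eqref{eq:good}. The second sheet follows by arrow reversal. Let $\Delta<1$. Shift so that $|\delta_2|\le\ell/2$. If $\delta_1<0$, then $(-\delta_2,-\delta_1)$ satisfies \eqref{eq:good}. If $\delta_1>\ell$, then $(\ell-\delta_2,\ell-\delta_1)$ does.
\end{proof}

\subsection{The surface tension}
Define the set of \emph{disordered slopes} $\LL_w\subset(-\hf,\hf)^2$ by
\[
(s,t)\ne(0,0)\quad(\Delta<1),\qquad\qquad |\artanh2t-\artanh2s|>\omega w\quad(\Delta\ge1).
\]
For $\Delta>1$ the excluded set is the closure of the lens of Bukman and Shore \cite{BS}, whose interior carries no pure states \cite{Ag}. For $\Delta=1$ it is the diagonal.

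\begin{thm}\label{thm:sigma}
Let $\Delta\in\R$ and $w=u-v\in(0,\ell)$.
\begin{enumerate}
\item The map $\Sigma=(s_v,s_u)$ is an analytic diffeomorphism of $\F$ onto $\LL_w$.
\item On $\LL_w$ the function $\sigma_w$ is real analytic, its Hessian is positive definite, and
\[
\nabla\sigma_w(s_v,s_u)=(-H_u,H_v),\qquad \det\Hess\sigma_w=\kappa(\alpha)^2 .
\]
In particular, for $\Delta<1$ it is strictly convex in the interior of $\square$.
\item The map $(s_v,H_v)$ is a diffeomorphism of $\F$ onto an open set $\mathcal D$ which does not depend on $u$ or $v$. The function $\H_w$ is analytic on $\mathcal D$, and
\begin{equation}\label{eq:dH}
d\,\H_{u-v}(s_v,H_v)=s_u\,dH_v+H_u\,ds_v .
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
Write $ds_u\wedge ds_v=\mathcal J\,d\alpha\wedge d\beta$. From $dH_u=d^cs_u$ and $dH_v=d^cs_v$ we get an identity of quadratic forms,
\begin{equation}\label{eq:quad}
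-dH_u\,ds_v+dH_v\,ds_u=\kappa\,\mathcal J\,(d\alpha^2+d\beta^2).
\end{equation}
The left side is nonnegative by Proposition \ref{prop:sub}, because the subdifferential of a convex function is monotone. Hence $\mathcal J\ge0$.

We exclude zeros of $\mathcal J$ by Lewy's argument \cite{Le}. At a zero, $f=s_v-c\,s_u$ has a critical point for some real $c$. It is not constant on its sheet: on the line $\beta=v$ we have $s_v=0$ while $s_u$ is strictly monotone, so constancy would force $c=0$ and $ds_v=0$. The first nonconstant Taylor term of $f$ is thus a harmonic polynomial of degree at least $2$. Since $ds_u\ne0$, the first term of $ds_u\wedge df$ is a nonzero harmonic polynomial of positive degree. So $\mathcal J$ changes sign, a contradiction. Therefore $\Sigma$ is a local diffeomorphism.

By Lemma \ref{lem:ext}, $\Sigma$ takes values in the open square. Consider a sequence leaving every compact subset of the first sheet. After passing to a subsequence there are three cases.
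\begin{itemize}
\item If $\alpha\to0$, then $\Sigma\to\pa\square$. This follows from \eqref{eq:small}, since one of $\beta-u$, $\beta-v$ stays away from the lines of reflection.
\item If $\alpha\to\alpha_*$ and $\beta$ converges, then $\Sigma\to(s_*(\beta-v),s_*(\beta-u))$ by Dini's theorem.
\item If $\Delta\ge1$ and $|\beta|\to\infty$, then $\Sigma\to\pa\square$ for $\Delta>1$, because $|s|\ge|s_*|$. For $\Delta=1$ we have $s_u-s_v\to0$ by Lemma \ref{lem:pos}.
\end{itemize}

Let $\Delta<1$. The functions $s_u,s_v$ have no common zero, so $\Sigma:\F\to\LL_w$ is proper, and hence is a covering. A point $(0,t)$ with $t>0$ can only come from the line $\beta=v$, on which $s_u$ is strictly monotone. So the covering has degree one.

Let $\Delta\ge1$. The cluster points above lie on $\pa\square$ or on the curve $\artanh2t-\artanh2s=\omega w$, which cuts the open square into two parts. The image of the first sheet is open, and it meets each part in a relatively closed set. It contains no point $(0,t)$ with $t<0$. So it misses the lower part, and being open it misses the curve. Thus the first sheet covers the upper part properly, with degree one as before. The second sheet gives the other component of $\LL_w$. This proves (1).

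By (1) and \eqref{eq:sub}, $\pa\sigma_w$ has an analytic selection on $\LL_w$, which is therefore the gradient. The left side of \eqref{eq:quad} is the pullback of $\Hess\sigma_w$ by $\Sigma$, whose Jacobian is $-\mathcal J$. This proves (2).

By (2), $t=s_u$ is the unique maximizer in the definition of $\H_w(s_v,H_v)$. So $(s_v,H_v)$ determines $\Sigma(z)$, and hence $z$. The image does not depend on $v$, since changing $v$ translates $\beta$. Differentiating $\H_w(s_v,H_v)=H_vs_u-\sigma_w(s_v,s_u)$ gives \eqref{eq:dH}.
\end{proof}

Together with continuity and the frozen value $\sigma_w(\hf,\hf)=-\log a(w)$, the theorem determines $\sigma_w$ on the closure of $\LL_w$. For $\Delta\le1$ this is the whole square.

\section{Limit shapes and their integrability}\label{sec:shape}

\subsection{The Hamiltonian system}
Let $v(x)$ be smooth and $L$-periodic. Call $u$ \emph{admissible} if $0<u-v(x)<\ell$ for all $x$, which is the condition for positive weights. Let $u(y)$ be smooth with admissible values. From now on $h$ is the macroscopic height function minus $(x+y)/2$. As in \cite{KRS}, we study the Euler--Lagrange equation of
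\begin{equation}\label{eq:action}
\iint\sigma_{u(y)-v(x)}(\pa_xh,\pa_yh)\,dx\,dy
\end{equation}
for smooth $h$ with disordered slopes. By Theorem \ref{thm:sigma}, such an $h$ defines a smooth map $z(x,y)\in\F$, and the equation says that
\begin{equation}\label{eq:EL}
dh=s_{v(x)}(z)\,dx+s_{u(y)}(z)\,dy,\qquad dh^*=H_{v(x)}(z)\,dx+H_{u(y)}(z)\,dy
\end{equation}
for some locally defined function $h^*$.

The phase space $\mathcal P$ consists of pairs of smooth functions $(h,\varpi)$ of $x$, where $h(x+L)-h(x)$ is a fixed constant, $\varpi$ is periodic, and $(h',\varpi)$ takes values in $\mathcal D$. The bracket and the Hamiltonians are
\[
\{F,G\}=\int_0^L\Big(\frac{\delta F}{\delta h}\frac{\delta G}{\delta\varpi}-\frac{\delta F}{\delta\varpi}\frac{\delta G}{\delta h}\Big)dx,\qquad
\Ham_u=\int_0^L\H_{u-v(x)}(h',\varpi)\,dx .
\]
Up to an affine change of variables, these are the Hamiltonians of \cite{KRS}. A point of $\mathcal P$ defines a smooth \emph{loop} $z(x)$ in $\F$ by $(h',\varpi)=(s_{v(x)},H_{v(x)})(z(x))$. By \eqref{eq:dH},
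\begin{equation}\label{eq:grad}
\frac{\delta\Ham_u}{\delta\varpi}=s_u(z(x)),\qquad\frac{\delta\Ham_u}{\delta h}=-\pa_x\,H_u(z(x)).
\end{equation}
So \eqref{eq:EL} is the flow of $\Ham_{u(y)}$, with $\varpi=\pa_xh^*$.

\subsection{Poisson commutativity}

\begin{thm}\label{thm:comm}
For every $\Delta\in\R$, every $v(x)$ and all admissible $u,w$,
\[
\{\Ham_u,\Ham_w\}=0\qquad\text{on all of }\mathcal P .
\]
Hence each $\Ham_w$ is conserved by every solution of \eqref{eq:EL} on the cylinder, for every $u(y)$.
\end{thm}
\begin{proof}
By \eqref{eq:grad}, the bracket is the integral of $s_u\,dH_w-s_w\,dH_u$ over the loop. We may assume $u>w$, and then $0<u-w<\ell$ because both are admissible. Apply \eqref{eq:dH} to the model with spectral parameter $u-w$:
\[
s_u\,dH_w-s_w\,dH_u=d\big(\H_{u-w}(s_w,H_w)-s_wH_u\big).
\]
The function in parentheses is single valued on $\F$, so the integral vanishes.
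\end{proof}

\begin{remark}
The bilinear identities of \cite{KRS} say that the integrand of the bracket is a closed form. For $\Delta<1$ the space $\F$ is an annulus, so exactness is an additional statement. The primitive found above is the grand canonical free energy of the $R$-matrix which intertwines the two rows.
\end{remark}

\subsection{Action-angle variables}
Fix a point of $\mathcal P$ with loop $z_0(x)$, and let $\Gamma$ be the image of the loop. Let $\phi$ be $\kappa$-harmonic near $\Gamma$. Choose a branch of $\phi^*$ along $z_0([0,L])$, and let $c_\phi=\oint_{z_0}d^c\phi$. The form $\phi\,dH_v+\phi^*ds_v$ is closed for every $v$, because $d\phi\wedge d^cs_v+d^c\phi\wedge ds_v=0$. So near the given point we can define
\begin{equation}\label{eq:J}
J_\phi=\int_0^L\Big(\int_{z_0(x)}^{z(x)}\phi\,dH_{v(x)}+\phi^*\,ds_{v(x)}\Big)dx-c_\phi\,h(0),
\end{equation}
with the inner integral taken along a short path.

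\begin{lem}\label{lem:heis}
We have $\Ham_u=J_{s_u}+\mathrm{const}$, and the bracket of two functionals \eqref{eq:J} is the constant
\[
\{J_\phi,J_\psi\}=\Omega(\phi,\psi):=\oint_{z_0}(\phi\,d^c\psi-\psi\,d^c\phi).
\]
\end{lem}
\begin{proof}
Varying \eqref{eq:J} and integrating by parts gives
\begin{equation}\label{eq:dJ}
\delta J_\phi=\int_0^L\big(\phi(z(x))\,\delta\varpi-\pa_x\phi^*(z(x))\,\delta h\big)\,dx .
\end{equation}
The first claim now follows from \eqref{eq:grad}. The bracket is the integral of $\phi\,d^c\psi-\psi\,d^c\phi$ over the loop $z$. This form is closed, so $z$ may be replaced by $z_0$.
\end{proof}

Thus every $J_\phi$ is an affine function of time under every flow $\Ham_u$. We next show that there are enough of them.

Call a point of $\mathcal P$ \emph{generic} if its loop is an immersion whose self-intersections are transversal double points. By transversality, such points form an open dense set in the $C^\infty$ topology. Call the point \emph{simple} if its loop is an embedding. A family of functionals is \emph{complete} at a point if no nonzero tangent vector is annihilated by all their differentials.

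\begin{lem}\label{lem:complete}
Let the point be generic. Let $U\supset\Gamma$ be a relatively compact domain in $\F$ with smooth boundary, and let $G_\zeta$ be the Dirichlet Green function of $\operatorname{div}(\kappa\nabla\cdot)$ in $U$ with pole $\zeta$. Choose a small closed disc in each component of $U\setminus\Gamma$, and a countable dense subset $E$ of their union. Then the functionals $J_{G_\zeta}$, $\zeta\in E$, are complete at the point and at all nearby points.
\end{lem}
\begin{proof}
For nearby loops, each component of the complement still contains one of the discs. Fix such a loop and a tangent vector $(\delta h,\delta\varpi)$. The right side of \eqref{eq:dJ}, with $\pa_x\phi^*$ read as $d^c\phi(z')$, makes sense for every smooth $\phi$. It defines a distribution $\nu$ of order one supported on the loop. Its Green potential $\zeta\mapsto\nu(G_\zeta)$ is locally integrable in $U$ and analytic off the loop.

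If the potential vanishes on $E$, it vanishes almost everywhere, and so $\nu=0$. Away from the double points, a test function has arbitrary values and normal derivatives on the loop. Hence $\delta\varpi=\delta h=0$ there, and by continuity everywhere.
\end{proof}

By \emph{action-angle variables} for a family of Hamiltonians $\Ham_u$ on an open set we mean functionals $\mathcal I_k,\Phi_k$, $k\ge1$, which are complete at each point of the set and satisfy
\begin{gather*}
\{\mathcal I_k,\mathcal I_l\}=\{\Phi_k,\Phi_l\}=0,\qquad\{\Phi_k,\mathcal I_l\}=\delta_{kl},\\
\{\mathcal I_k,\Ham_u\}=0,\qquad\{\Phi_k,\Ham_u\}=\mathrm{const}.
\end{gather*}

\begin{thm}\label{thm:aa}
Let $\Delta$ and $v(x)$ be arbitrary.
\begin{enumerate}
\item Near every generic point of $\mathcal P$, any finite family of Hamiltonians $\Ham_u$ has action-angle variables of the form \eqref{eq:J}.
\item Near every simple point, the family of all $\Ham_u$ has such variables.
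\end{enumerate}
\end{thm}
\begin{proof}
Let $\mathcal V$ be a space of $\kappa$-harmonic functions on a connected neighborhood of $\Gamma$ for which the $J_\phi$, $\phi\in\mathcal V$, are complete. Then $\Omega$ is nondegenerate on $\mathcal V$. Indeed, if $\Omega(\phi,\mathcal V)=0$, the Hamiltonian vector field $(\delta h,\delta\varpi)=(\phi(z),\pa_x\phi^*(z))$ of $J_\phi$ vanishes by completeness. So $\phi$ has zero Cauchy data on $\Gamma$, and $\phi=0$.

(1) Let $\mathcal V$ be spanned by the $G_\zeta$, $\zeta\in E$, and the given functions $s_u$. It has countable dimension, and the $s_u$ span a finite dimensional isotropic subspace by Theorem \ref{thm:comm}. The symplectic Gram--Schmidt process extends a basis of this subspace to a Darboux basis of $\mathcal V$. By Lemmas \ref{lem:heis} and \ref{lem:complete}, the corresponding functionals are the required variables.

(2) It suffices to find isotropic spaces $\mathcal V_1,\mathcal V_2$ of countable dimension such that $\mathcal V_1+\mathcal V_2$ gives a complete family and $\Omega(\mathcal V_1,s_u)=0$ for all $u$. Then $\Omega$ pairs them nondegenerately, and the Gram--Schmidt process gives dual bases. The basis of $\mathcal V_1$ gives the actions and that of $\mathcal V_2$ the angles.

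Suppose $\Gamma$ bounds a disc, and let $U$ be a slightly larger disc. Let $\mathcal V_1$ be spanned by the $G_\zeta$ with $\zeta\in E$ outside $\Gamma$, and $\mathcal V_2$ by those with $\zeta\in E$ inside. Stokes' theorem inside $\Gamma$ gives $\Omega(\mathcal V_1,\mathcal V_1)=\Omega(\mathcal V_1,s_u)=0$. Stokes' theorem between $\Gamma$ and $\pa U$, with the Dirichlet condition, gives $\Omega(\mathcal V_2,\mathcal V_2)=0$.

Otherwise $\Delta<1$ and $\Gamma$ winds once around $\F$. For $k\ge0$ let $f_k,g_k$ be a basis of solutions of
\[
(\kappa f')'=(k\pi/\ell)^2\,\kappa f .
\]
Choose $f_k$ so that $s(\alpha,\delta)=\sum_kc_kf_k(\alpha)\sin(k\pi\delta/\ell)$, which is possible because $s$ is $\kappa$-harmonic and odd. Let $\mathcal V_1$ be spanned by the products of $f_k(\alpha)$ with $\cos(k\pi\beta/\ell)$ and $\sin(k\pi\beta/\ell)$. Define $\mathcal V_2$ in the same way from $g_k$. Computing $\Omega$ on a circle $\alpha=\mathrm{const}$ gives the required vanishing.

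For completeness, take $U=\{\alpha_1<\alpha<\alpha_2\}$, with the two discs close to the two boundary circles. For $\zeta\in E$, the Fourier series of $G_\zeta$ in $\beta$ converges in $C^1$ near $\Gamma$, and its terms lie in $\mathcal V_1+\mathcal V_2$. So Lemma \ref{lem:complete} applies.
\end{proof}

The frequencies are explicit. In the contractible case, Green's formula shows that $J_{G_\zeta}$, with $\zeta$ inside $\Gamma$, moves with velocity $\pm s_u(\zeta)$. In the winding case they are multiples of the Fourier coefficients of $s_u$.

\subsection{Linearization of the Euler--Lagrange equation}
For constant $u$ and $v$, the next theorem is the tangent plane representation of Kenyon and Prause \cite{KP}, which is used for the six vertex model in \cite{BO,Bu}. It is related to the generalized hodograph method \cite{Ts,DSY}. It survives in the inhomogeneous model because $\F$ and $\kappa$ do not depend on the spectral parameters. Put
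\[
\psi(x,y;\zeta)=\int_0^xs_{v(x')}(\zeta)\,dx'+\int_0^ys_{u(y')}(\zeta)\,dy',\qquad\zeta\in\F .
\]

\begin{thm}\label{thm:hod}
Let $h$ solve \eqref{eq:EL}. Near every point where $dz\neq0$ there is a $\kappa$-harmonic function $\phi$ such that $z(x,y)$ is a nondegenerate critical point of
\[
\zeta\mapsto\phi(\zeta)+\psi(x,y;\zeta),
\]
and $h(x,y)$ is the critical value. Conversely, for every $\kappa$-harmonic $\phi$, the critical value at a nondegenerate critical point solves \eqref{eq:EL} locally.
\end{thm}
\begin{proof}
Define $\psi^*$ like $\psi$, with $H$ in place of $s$. Then $d_\zeta\psi^*=d^c_\zeta\psi$. For the converse, note that a critical point of $\phi+\psi$ is also critical for $\phi^*+\psi^*$. So the two critical values $h,h^*$ have the differentials \eqref{eq:EL}.

Now let $h$ be a solution. The two forms in \eqref{eq:EL} are closed, so
\[
ds_v(\pa_yz)=ds_u(\pa_xz),\qquad d^cs_v(\pa_yz)=d^cs_u(\pa_xz).
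\]
Suppose that $\pa_xz=c_1\xi$ and $\pa_yz=c_2\xi$ at some point, with a vector $\xi\ne0$. Then $f=c_2s_v-c_1s_u$ satisfies $df(\xi)=d^cf(\xi)=0$, so $df=0$. Since $ds_u\wedge ds_v\ne0$, we get $c_1=c_2=0$. Thus $z$ is a local diffeomorphism wherever $dz\ne0$.

Define $\phi$ and $\phi^*$ by $\phi(z)=h-\psi(x,y;z)$ and $\phi^*(z)=h^*-\psi^*(x,y;z)$. By \eqref{eq:EL}, at $\zeta=z(x,y)$ we have $d\phi=-d_\zeta\psi$ and $d\phi^*=-d_\zeta\psi^*$. Hence $d\phi^*=d^c\phi$, so $\phi$ is $\kappa$-harmonic and $z$ is a critical point. Differentiating the critical point equation in $x$ and $y$ shows that the image of the Hessian contains $ds_v$ and $ds_u$. So the critical point is nondegenerate.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Theorem \ref{thm:sigma} supplies everything that the two conjectures of \cite{KRS} were needed for, but it does not prove them. We locate the Bethe roots only when they are close to a real segment. Their position for the homogeneous lattice in a large field remains open in general; see \cite{BO} for square ice.

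The variables of Theorem \ref{thm:aa} are local, and they are complete in the sense that their differentials separate tangent vectors. We do not describe their range or prove that they separate points. For a loop with self-intersections, we do not know whether one set of actions serves all the Hamiltonians at once.

Finally, as in \cite{KRS}, we take the variational problem \eqref{eq:action} as the starting point and consider solutions in the disordered phase. It would be interesting to extend the conservation laws to limit shapes which contain frozen or antiferroelectric facets.

\end{document}
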